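\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\N}{\mathcal N}
\newcommand{\bN}{\bar{\mathcal N}}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\A}{\mathcal A}
\newcommand{\Ha}{\mathcal H}
\newcommand{\D}{\mathbf D}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{The sharp threshold in the limit of vanishing surface tension\\ and density ratio for the two-phase Euler equations}
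\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A drop of ideal fluid of density $1$ moves in a second ideal fluid of density $\rho$, with surface tension $\e^2$, in any dimension and with vorticity in both phases. Let $\rho,\e\to0$ with $\rho/\e\to\lambda\in[0,\infty]$. We prove that Sobolev bounds hold uniformly near a smooth datum with Rayleigh--Taylor coefficient $a>0$ if and only if $\lambda<\infty$ and $\lambda|v_+-v_-|^2<2\sqrt a$ at every point of the interface. Below this threshold the solutions converge smoothly to the free boundary flow in vacuum. Above it, generic smooth data admit no uniform bound on any time interval. If the limiting pressure is positive, convergence in the energy norm holds nevertheless, for all dissipative weak solutions and with no relation between $\rho$ and $\e$.
\end{abstract}

\section{Introduction}

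\subsection{Description of the problem}
Let $S_t\subset\R^n$, $n\ge2$, be a compact connected hypersurface with interior $\Omega_t^+$, exterior $\Omega_t^-$, outward normal $N$ and mean curvature $\kappa=\dv_SN$. The two regions hold fluids of densities $\rho_+=1$ and $\rho_-=\rho\in(0,1]$. With $\D_\pm=\partial_t+v_\pm\cdot\nabla$ and $\e\in(0,1]$, the motion obeys
\begin{equation}\tag{E}\label{E}
\rho_\pm\D_\pm v_\pm=-\nabla p_\pm,\qquad \dv v_\pm=0\qquad\text{in }\Omega_t^\pm,
\end{equation}
\begin{equation}\tag{BC}\label{BC}
v_+\cdot N=v_-\cdot N=V,\qquad p_+-p_-=\e^2\kappa\qquad\text{on }S_t,
\end{equation}
where $V$ is the normal velocity of $S_t$. Setting $\rho=\e=0$ leaves a drop in vacuum:
\begin{equation}\tag{E$_0$}\label{E0}
\begin{gathered}
\partial_tv^\infty+v^\infty\cdot\nabla v^\infty=-\nabla p^\infty,\quad\dv v^\infty=0\quad\text{in }\Omega_t^\infty,\\
v^\infty\cdot N=V,\quad p^\infty=0\quad\text{on }S^\infty_t=\partial\Omega^\infty_t .
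\end{gathered}
\end{equation}
Two quantities on the interface decide whether \eqref{E0} is a good approximation. They are the slip $w$, which is tangent to $S_t$, and the Rayleigh--Taylor coefficient $a$:
\[
w=v_+-v_-,\qquad a=-\partial_Np^\star,\qquad\text{where}\quad-\Delta p^\star=\tr(\nabla v_+)^2\ \text{ in }\Omega^+_t,\quad p^\star|_{S_t}=0 .
\]
Both are determined by the state $(S_t,v)$, without reference to $\rho$ or $\e$.

Problem \eqref{E0} is locally well-posed when $a>0$ \cite{Wu,Lind,CS,IPTT}. The two-phase problem is ill-posed for $\e=0$ \cite{Ebin} and well-posed for fixed $\e>0$ \cite{Amb,AM2,CCS1,SZ3}. The limit $\e\to0$ for one fluid was treated in \cite{AM1,SZ1}, and the limit $\rho\to0$ at fixed $\e$ in \cite{CCS2,P1}.

For the joint limit, Pusateri \cite{P2} obtained uniform estimates and convergence when $a>0$ and $\rho\le\e^{3/2}$. As far as we know, this is still the best range for flows with vorticity. For irrotational flows whose interface is a graph, Lannes \cite{Lannes} found a sufficient criterion for stability, which involves the supremum of the slip and a constant depending on the shape of the interface. He deduced convergence for $\rho=o(\e)$. His theorem also covers shallow water and density ratios of order one, which are not our concern. Neither paper proves a converse.

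We show that the exact condition for uniform estimates in the joint limit is the pointwise inequality
\begin{equation}\tag{K}\label{K}
\frac{\rho}{1+\rho}\,|w(x)|^2<2\e\sqrt{a(x)}\qquad\text{for all }x\in S_t ,
\end{equation}
with a uniform margin. Sufficiency is Theorem \ref{stab}, necessity is Theorem \ref{instab}, and Corollary \ref{iff} combines them. Theorem \ref{weak} shows that convergence in a weak norm does not require any relation between the parameters.

Section \ref{lin} explains the origin of \eqref{K}. Section \ref{statements} defines the energy and states the results, and Section \ref{proofs} proves them. The elliptic and commutator estimates are in the appendix.

\subsection{The linearized equation and Kelvin's condition}\label{lin}
Put
\[
\beta=\frac\rho{1+\rho},\qquad\beta'=\frac\rho{(1+\rho)^2},\qquad\bar v=v_+-\beta w,\qquad\D=\partial_t+\bar v\cdot\nabla\quad\text{on }S_t.
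\]
In the frame moving with $\bar v$, a short wave with wave vector $\eta$ has squared frequency
\[
\frac{|\eta|}{1+\rho}\big(a+\e^2|\eta|^2\big)-\beta'(w\cdot\eta)^2 .
\]
This is Kelvin's dispersion relation with $a$ in place of gravity. It is positive for all $\eta\neq0$ exactly when \eqref{K} holds. In \cite{P2} the last term is absorbed by the capillary term alone. Near the threshold all three terms have the same size, at $|\eta|\sim1/\e$, so we keep all of them in the energy, as in \cite{Lannes}.

Our main tool is an estimate for this energy that holds for \emph{all} $\rho$ and $\e$, whatever the sign of the energy, and is linear in the highest norms. When the energy is coercive, it gives uniform bounds. When the energy is negative, logarithmic convexity in the manner of \cite{AN} gives rapid growth of the nonlinear solution itself, with no need to construct unstable modes.

The use of the curvature as unknown, the operator $\Delta_S\bN$ below, and the identities behind Lemmas \ref{RT} and \ref{ops} come from Shatah and Zeng \cite{SZ1,SZ2} and Pusateri \cite{P2}. Transport by a mean velocity is a familiar device for vortex sheets; see \cite{SWZ}. Theorem \ref{weak} uses the relative energy method \cite{Wie}. Its interface term is akin to the weighted volume of \cite{FH} and to the distance functional of \cite{IPTT}.

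\section{Theorems on Energy Estimates}\label{statements}

\begin{defin}
Fix a smooth compact connected hypersurface $\Sigma$ with normal $\nu$, and let $r_0=n/2+2$. We consider surfaces
\[
S=S_\vp=\{y+\vp(y)\nu(y):y\in\Sigma\},\qquad|\vp|_{r_0}\le\delta,
\]
with $\delta=\delta(\Sigma)$ small. Here $|\cdot|_r$ is the norm of $H^r(\Sigma)$, and functions on $S$ are pulled back to $\Sigma$. The norm of $H^r(\Omega^\pm)$ is $\|\cdot\|_r$. A state is \emph{smooth} if $\vp$ and $v_\pm$ lie in every $H^r$. Its low and high norms are
\begin{gather*}
M=|\vp|_{s_0}+\|v_+\|_{s_0}+\|v_-\|_{s_0},\\
X_r=1+|\vp|_r+\sqrt\rho\,|\vp|_{r+1/2}+\e|\vp|_{r+1}+\|v_+\|_r+\|v_-\|_{r-1}+\sqrt\rho\,\|v_-\|_r .
\end{gather*}
The integer $s_0=s_0(n)$ is fixed in the appendix, and $s_1$ is the least multiple of $3$ with $s_1\ge s_0+3$. A solution is \emph{$K$-bounded} on $[0,T]$ if it exists and is smooth there, with $|\vp|_{r_0}\le\delta$ and $M\le K$.
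\end{defin}

Constants in $\ls$ and $O(\cdot)$ may depend on $\Sigma$, $K$ and the Sobolev indices. They never depend on $\rho$ or $\e$.

Let $\Ha_\pm f$ be the extension of $f$ to $\Omega^\pm$ with least Dirichlet integral, and let $\N_\pm f=\pm\partial_N\Ha_\pm f$. These operators are symmetric, kill constants, and are coercive in $H^{1/2}$ on functions of mean zero. We set
\[
\M=\N_-+\rho\N_+,\qquad\bN=\N_+\M^{-1}\N_-=\N_-\M^{-1}\N_+,\qquad L=-\Delta_S\bN,\qquad(f,g)=\int_Sg\,\bN f\,dS,
\]
where $\M^{-1}$ acts on functions of mean zero. On such functions $\bN=(\N_+^{-1}+\rho\N_-^{-1})^{-1}$, so $(f,f)\approx|f|^2_{1/2}$.

\begin{defin}
For $s=3k\ge s_1$ let $\xi=L^{k-1}\kappa$ and $\zeta=L^{k-1}\D\kappa$; both have mean zero. With $\omega_\pm=\curl v_\pm$, define
\begin{gather*}
\Q(f,g)=\int_S\big(\e^2\nabla\bN f\cdot\nabla\bN g+a\,\bN f\,\bN g\big)\,dS-\beta'(\nabla_wf,\nabla_wg),\\
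E=\tfrac12(\zeta,\zeta)+\tfrac12\Q(\xi,\xi),\qquad E_\omega=\|\omega_+\|_{s-1}^2+\|\omega_-\|_{s-2}^2+\rho\|\omega_-\|_{s-1}^2 .
\end{gather*}
We also write $|f|_*^2=|f|_1^2+\rho|f|_{3/2}^2+\e^2|f|_2^2$.
\end{defin}

\begin{pro}\label{main}
For all $\rho,\e\in(0,1]$, every $K$-bounded solution satisfies
\begin{gather}
X_s^2\approx1+|\xi|_*^2+|\zeta|_{1/2}^2+E_\omega,\label{equiv}\\
\Big|\frac{dE}{dt}\Big|+\Big|\frac{dE_\omega}{dt}\Big|\ls X_s^2 .\label{dE}
\end{gather}
\end{pro}

\begin{teo}[Energy estimates]\label{stab}
Given $\Lambda,K_0\ge1$ and $c_0\in(0,1)$, there are $T,K>0$, depending only on these numbers and $\Sigma$, with the following property. Let $\rho\le\Lambda\e$, and let a smooth datum satisfy $|\vp|_{r_0}\le\delta/2$, $X_{s_1}\le K_0$ and
\begin{equation}\label{Kc}
a\ge c_0,\qquad\beta|w|^2\le2(1-c_0)\,\e\sqrt a\qquad\text{on }S_0 .
\end{equation}
Then the solution of \eqref{E}--\eqref{BC} is $K$-bounded on $[0,T]$ and satisfies \eqref{Kc} there with $c_0/2$ in place of $c_0$. Moreover, for every $s=3k\ge s_1$,
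\[
\sup_{0\le t\le T}X_s(t)\le C_sX_s(0),
\]
with $C_s$ independent of $\rho$ and $\e$.
\end{teo}

For the converse, fix a sequence of parameters
\begin{equation}\label{seq}
\rho_m\to0,\qquad\e_m\to0,\qquad\rho_m/\e_m\to\lambda\in[0,\infty],
\end{equation}
and a smooth datum $(\Sigma,v^0)$. We perturb only its interface. Since $\Sigma$ is connected, $v^0_\pm$ extend to divergence-free fields $U_\pm\in H^\infty(\R^n)$; see \cite{KMPT}. For small $\vp\in C^\infty(\Sigma)$, the datum $(S_\vp,v^\vp)$ is given by
\[
v^\vp_+=U_+,\qquad v^\vp_-=U_-+\nabla\theta,
\]
where $\theta$ is harmonic outside $S_\vp$, $\nabla\theta\in L^2$, and $\partial_N\theta=(U_+-U_-)\cdot N$. For $\vp=0$ this is the original datum.

\begin{teo}[Instability above the threshold]\label{instab}
Let $0<\lambda\le\infty$, and suppose that at some point of $\Sigma$
\begin{equation}\label{viol}
w\ne0,\qquad|w|^4>4\lambda^{-2}a\qquad(\lambda^{-2}=0\text{ if }\lambda=\infty).
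\end{equation}
Then there is a neighbourhood $\mathcal U$ of $0$ in $C^\infty(\Sigma)$ such that every $\vp$ in a residual subset of $\mathcal U$ has the following property. For all $K,T>0$ there are infinitely many $m$ for which the solution with datum $(S_\vp,v^\vp)$ and parameters $(\rho_m,\e_m)$ is not $K$-bounded on $[0,T]$.
\end{teo}

\begin{cor}[The sharp threshold]\label{iff}
Assume \eqref{seq}, and let $(\Sigma,v^0)$ be a smooth datum with $a>0$. The following are equivalent.
\begin{enumerate}
\item[(i)] There are $K$ and $T>0$ such that, for all large $m$, all solutions issued from some fixed $C^\infty$ neighbourhood of the datum are $K$-bounded on $[0,T]$.
\item[(ii)] $\lambda<\infty$, and $\lambda|w|^2<2\sqrt a$ at every point of $\Sigma$.
\end{enumerate}
\end{cor}

Here and below, velocities on nearby domains are compared after pull-back by the diffeomorphisms $\Psi$ of the appendix.

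\begin{cor}[Convergence of solutions]\label{conv}
Assume \eqref{seq} with $\lambda<\infty$. Let $(S^\infty_t,v^\infty)$ be a smooth solution of \eqref{E0} on $[0,T]$. Let $v_-^\infty$ be a smooth Euler flow outside $S_t^\infty$ with the same normal velocity. Suppose that $a>0$ and $\lambda|v^\infty-v_-^\infty|^2<2\sqrt a$ on $S^\infty_t$ for $0\le t\le T$. Then, for large $m$, the solutions of \eqref{E}--\eqref{BC} with the same datum exist on all of $[0,T]$. They converge to $(S_t^\infty,v^\infty,v_-^\infty)$ in every Sobolev norm, uniformly in time.
\end{cor}

Above the threshold, smoothness is lost, and we turn to weak solutions.

\begin{defin}
Let $\chi(t,x)\in[0,1]$ be integrable in $x$, and put $\varrho=\chi+\rho(1-\chi)$. Let $v\in L^\infty_tL^2_x$ be divergence free. The pair $(\chi,v)$ is a \emph{dissipative solution} with datum $(\mathbf 1_{\Omega_0^+},v^0)$ if there are a function $d(t)$ and matrix-valued measures $\mathfrak R_t$, of total mass at most $n\,d(t)$, such that for a.e.\ $t$
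\begin{align*}
\Big[\int\chi f\Big]_0^t&=\int_0^t\!\!\int\chi\,(\partial_tf+v\cdot\nabla f),\\
\Big[\int\varrho v\cdot U\Big]_0^t&=\int_0^t\!\!\int\varrho v\cdot(\partial_tU+v\cdot\nabla U)+\int_0^t\!\!\int\nabla U:d\mathfrak R,\\
\frac12\int\varrho|v|^2(t)+d(t)&\le\frac12\int\varrho(0)|v^0|^2+\e^2|S_0| .
\end{align*}
The test functions are smooth, $f$ is constant outside a compact set, and $U$ is divergence free with compact support.
\end{defin}

Classical solutions are dissipative, with $d=\e^2|S_t|$ and $\mathfrak R_t=-\e^2(I-N\otimes N)\,dS$. The definition also allows changes of topology, mixing, and $\e=0$.

\begin{teo}[Convergence for all parameters]\label{weak}
Let $(S_t^\infty,v^\infty)$ be a smooth solution of \eqref{E0} on $[0,T]$ with $a>0$ and $p^\infty>0$ in $\Omega_t^\infty$. Write $\chi^\infty=\mathbf 1_{\Omega_t^\infty}$. Let $\rho\in(0,1]$ and $\e\in[0,1]$. Then every dissipative solution with $\Omega_0^+=\Omega_0^\infty$ and $v^0_+=v^\infty(0)$ satisfies, for a.e.\ $t\le T$,
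\[
\|\chi-\chi^\infty\|_{L^1}+\|\chi v-\chi^\infty v^\infty\|_{L^1}+\Big(\int_{\Omega_t^\infty}\chi|v-v^\infty|^2\Big)^{1/2}\le C(\sqrt\rho+\e).
\]
The constant depends only on the limit solution and on $\|v^0_-\|_{L^2}$.
\end{teo}

Some comments are in order.
\begin{enumerate}
\item If $\rho=o(\e)$, the second condition in \eqref{Kc} is automatic for small $\e$. This covers the range of \cite{P2}, and gives the convergence result of \cite{Lannes} for rotational drops. For $\rho\sim\e$ the constant $2$ is optimal, and for $\rho\gg\e$ uniform estimates fail near every datum.
\item The data in Theorem \ref{instab} are smooth and do not depend on $m$. The norm that becomes unbounded is the fixed norm $M$; see the end of Section \ref{ineq}.
\item For an irrotational drop with nonconstant velocity, $-\Delta p^\infty=|\nabla v^\infty|^2$. The maximum principle then gives both hypotheses of Theorem \ref{weak}. We do not know whether the hypothesis $p^\infty>0$ can be removed for rotational drops.
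\item We need more regularity than \cite{P2}, where $s>n/2+2$, and we have not optimized $s_0$. Theorem \ref{instab} concerns a violation of \eqref{K} at the initial time. We do not prove loss of regularity for a flow that first crosses the threshold at a later time.
\end{enumerate}

\section{Proofs of the statements}\label{proofs}

\subsection{Preliminary Estimates}
We consider a $K$-bounded solution at a fixed time. A \emph{scale} is a nondecreasing function $Z_r\ge1$ such that $|\vp|_r\ls Z_r$, $Z_{s_0-1}\ls1$, and $Z_{(1-\theta)r+\theta r'}\ls Z_r^{1-\theta}Z_{r'}^\theta$. In particular
\begin{equation}\label{convex}
Z_{r_1}Z_{r_2}\ls Z_{r_3}Z_{r_4}\quad\text{if }r_1+r_2=r_3+r_4\text{ and }r_3\le r_1,r_2\le r_4 .
\end{equation}
We use three scales, taken constant for $r\le1$: the norm $X_r$, and
\[
Y_r=1+|\vp|_r+\|v_+\|_{r-1/2}+\|v_-\|_{r-1/2},\qquad\Gamma_r=1+|\vp|_r .
\]
We write $f\in W_Z^j$ if $|f|_r\ls Z_{r+j}$ for all $r\ge0$, and $u\in W^j_Z(\Omega^\pm)$ if $\|u\|_r\ls Z_{r+j}$ for all $r\geq0$. A derivative raises $j$ by one. By \eqref{convex}, Moser's inequalities and Lemma \ref{ell}, the following rules hold.
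\begin{itemize}
\item $W^i\cdot W^j\subset W^j$ if $0\le i\le\min(j,3)$, on $S$ and in $\Omega^\pm$.
\item Traces of $W^j(\Omega^\pm)$ lie in $W^{j+1/2}$, for $0\le j\le3$.
\item If $\|\nabla u\|_0\ls1$, $\Delta u\in W^{j+1}(\Omega^\pm)$ and $u|_S\in W^{j-1/2}$, with $\frac12\le j\le3$, then $\nabla u\in W^j(\Omega^\pm)$.
\end{itemize}
In every scale, $N$ and the metric $g_{ij}$ lie in $W^1$, while $\kappa$ and $\Pi=\nabla^\top N$ lie in $W^2$. The weights are accounted for by
\begin{equation}\label{weights}
\sqrt\rho\,W_Y^j\subset W_X^{j-1/2},\qquad W^j_Y\subset W_X^{j+1/2},\qquad\sqrt\rho\,\kappa\in W_X^{3/2},\qquad\e\kappa\in W_X^1 .
\end{equation}
On $S$ we have $v_\pm,w\in W_Y^1$ and $v_+,\bar v\in W_X^{1/2}$. An operator has \emph{order $m$} if it maps $W^j$ into $W^{j+m}$ for all $j\ge1$. Lemma \ref{ops} lists the orders we need.

Let $p^\star_\pm$ vanish on $S$ and solve $-\Delta p_\pm^\star=\dv(v_\pm\cdot\nabla v_\pm)$. Put $a_\pm=-\partial_Np_\pm^\star$, so that $a_+=a$. Problems in $\Omega^-$ are understood variationally in $\{u:\nabla u\in L^2\}$. This is the right class for the pressure, because $v_-$ and $\partial_tv_-$ have zero flux through large spheres. We normalize $q=p_-|_S$ to have mean zero.

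\begin{lem}[Estimates for the pressure]\label{press}
We have $a\in W_X^1$, $a_\pm\in W_Y^1$ and $q\in\rho W_Y^2$. There is $q_0\in\rho W_Y^1$ such that
\begin{equation}\label{dnp}
\partial_Np_+=-a+\N_+q_0+\e^2\bN\kappa,\qquad\partial_Np_-=-\rho a_--\N_-q_0+\rho\e^2\bN\kappa .
\end{equation}
Moreover $\|\nabla p_\pm\|_r\ls\rho_\pm X_{r+3}$, and $|\D a|_r+|\D w|_r\ls1$ for $r\le s_0-5$.
\end{lem}

\begin{proof}
We have $\|\nabla p_\pm^\star\|_0\le\|v_\pm\cdot\nabla v_\pm\|_0\ls1$. Also $\Delta p^\star_\pm\in W_Y^{3/2}(\Omega^\pm)$ and $\Delta p_+^\star\in W^1_X(\Omega^+)$. This gives the claims on $a_\pm$. Next,
\[
p_+=p_+^\star+\Ha_+(q+\e^2\kappa),\qquad p_-=\rho p_-^\star+\Ha_-q .
\]
Apply $\D_+=\D_-+\nabla_w$ to $w\cdot N=0$ and use \eqref{geo1}. The result is
\[
N\cdot(\D_+v_+-\D_-v_-)=b:=N\cdot\nabla_w(v_++v_-)\in W_Y^2 .
\]
By \eqref{E} this reads $\M q=\rho(a_+-a_--b-\e^2\N_+\kappa)$. Hence
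\[
q=q_0-\rho\e^2\M^{-1}\N_+\kappa,\qquad q_0=\rho\M^{-1}(a_+-a_--b)\in\rho W^1_Y .
\]
Since $\N_+-\rho\N_+\M^{-1}\N_+=\bN$, we obtain \eqref{dnp}. We also obtain $q\in\rho W_Y^2$, and therefore $\nabla p_\pm\in\rho_\pm W_Y^{5/2}(\Omega^\pm)\subset\rho_\pm W_X^3(\Omega^\pm)$.

The bound on $\D w$ follows from $\D_+w=-\nabla p_++\rho^{-1}\nabla p_--\nabla_wv_-$. Finally, $\D_+p^\star$ vanishes on $S$, and
\[
\Delta\D_+p^\star=-\D_+\tr(\nabla v_+)^2+2\nabla v_+:\nabla^2p^\star+\Delta v_+\cdot\nabla p^\star,\qquad\D_+\nabla v_+=-\nabla^2p_+-(\nabla v_+)^2 .
\]
The Dirichlet estimate bounds $\D_+p^\star$, and hence $\D a$.
\end{proof}

\begin{lem}\label{RT}
$\Delta_Sa-a\N_+\kappa\in W_X^{5/2}$.
\end{lem}

\begin{proof}
We work in the scale $X$. Let $\tilde N=\Ha_+N$ and $u=\tilde N\cdot\nabla p^\star$. Both factors lie in $W^{1/2}(\Omega^+)$, and $u|_S=-a$. Since
\[
\Delta u=2\nabla\tilde N:\nabla^2p^\star-\tilde N\cdot\nabla\tr(\nabla v_+)^2\in W^2(\Omega^+),
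\]
we have $\partial_Nu+\N_+a\in W^{3/2}$. On the other hand $\nabla p^\star=-aN$ on $S$, so \eqref{geo3} gives
\[
\partial_Nu=-\tr(\nabla v_+)^2+a\kappa-\tfrac12a\,\partial_N|\tilde N|^2 .
\]
The function $|\tilde N|^2-1$ vanishes on $S$ and has Laplacian $2|\nabla\tilde N|^2\in W^{3/2}(\Omega^+)$. Thus $\partial_N|\tilde N|^2\in W^1$, and we conclude that $\N_+a+a\kappa\in W^{3/2}$. By Lemma \ref{ops}, modulo $W^{5/2}$,
\[
\Delta_Sa\equiv-\N_+^2a\equiv\N_+(a\kappa)\equiv a\N_+\kappa.\qedhere
\]
\end{proof}

\begin{lem}[The curvature equation]\label{curv}
Let $\A=\e^2L+a\bN+\beta'\nabla_w\nabla_w$. Then $\D\kappa\in W_X^{5/2}$ and $\D^2\kappa+\A\kappa\in W_X^{5/2}$.
\end{lem}

\begin{proof}
The first claim is \eqref{geo2} with $u=\bar v$. For the second, use \eqref{geo4} with $u=v_\pm$. The quadratic terms satisfy $\mathcal K_2(v_+)\in W_X^{5/2}$ and $\rho\mathcal K_2(v_-)\in\rho W_Y^3\subset W_X^{5/2}$. Hence, modulo $W_X^{5/2}$,
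\[
\rho_\pm\D_\pm^2\kappa\equiv-\mathcal K(\nabla p_\pm)=\Delta_S\partial_Np_\pm+|\Pi|^2\partial_Np_\pm-\nabla^\top p_\pm\cdot\nabla\kappa .
\]
By \eqref{dnp} and \eqref{weights}, $\partial_Np_\pm\in W_X^2$. Also $\nabla q\cdot\nabla\kappa\in\rho W_Y^3$ and $|\nabla(\e\kappa)|^2\in W_X^2$. So the last two terms can be dropped. Adding the two equations gives
\[
\D_+^2\kappa+\rho\D_-^2\kappa\equiv-\Delta_Sa-(1+\rho)\e^2L\kappa+\Delta_S\big((\N_+-\N_-)q_0-\rho a_-\big).
\]
Since $\N_+-\N_-$ has order $0$, the last term lies in $\rho W_Y^3\subset W_X^{5/2}$. Lemmas \ref{RT} and \ref{ops} give $\Delta_Sa\equiv(1+\rho)a\bN\kappa$. Finally, $\D_+=\D+\beta\nabla_w$ and $\D_-=\D-(1-\beta)\nabla_w$, with $\rho(1-\beta)=\beta$. The mixed terms therefore cancel exactly:
\[
\D_+^2+\rho\D_-^2=(1+\rho)\D^2+\beta\nabla_w\nabla_w .
\]
Dividing by $1+\rho$ completes the proof.
\end{proof}

\begin{lem}\label{system}
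We have $\D\xi=\zeta+F$ and $\D\zeta+\A\xi=G$, where
\[
|\xi|_*+|\zeta|_{1/2}+|F|_*+|G|_{1/2}\ls X_s,\qquad|\xi|_{1/2}+|F|_{1/2}\ls X_{s-1/2}.
\]
\end{lem}

\begin{proof}
Here $F=[\D,L^{k-1}]\kappa$. In the scale $X$, both $L^{k-1}$ and $[\D,L^{k-1}]$ have order $s-3$. Applying them to $\kappa$, $\sqrt\rho\,\kappa$, $\e\kappa$ and $\D\kappa$ gives the bounds on $\xi$, $F$ and $\zeta$. Next,
\[
G=L^{k-1}(\D^2\kappa+\A\kappa)+[\D,L^{k-1}]\D\kappa-[L^{k-1},a\bN]\kappa-\beta'[L^{k-1},\nabla_w\nabla_w]\kappa .
\]
The first two terms lie in $W_X^{s-1/2}$ by Lemma \ref{curv}. The commutator $[L,a\bN]=[L,a]\bN+a[L,\bN]$ has order $3$, so the third term lies in $W_X^{s-1}$. In the scale $Y$, $[L,\nabla_w\nabla_w]$ has order $4$. Thus the fourth term lies in $\rho W_Y^s\subset W_X^{s-1/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{main}}
\emph{Proof of \eqref{equiv}.} One inequality follows from Lemma \ref{system}. For the other, put
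\[
\Theta=|\xi|_*+|\zeta|_{1/2}+E_\omega^{1/2}+X_{s-1/2}.
\]
It suffices to prove $X_s\ls\Theta$, because interpolation gives
\begin{equation}\label{interp}
X_{s-1/2}\ls X_s^{1-1/(2s)} .
\end{equation}

1) \emph{The interface.} Apply Lemma \ref{ops}(v) to $\kappa$, $\sqrt\rho\,\kappa$, $\e\kappa$ and $\D\kappa$. This gives
\[
|\kappa|_{s-2}+\sqrt\rho\,|\kappa|_{s-3/2}+\e|\kappa|_{s-1}+|\D\kappa|_{s-5/2}\ls\Theta .
\]
By \eqref{kap}, the three terms of $X_s$ that involve $\vp$ are bounded by $\Theta$.

2) \emph{The inner fluid.} We have $\D_+\kappa=\D\kappa+\beta\nabla_w\kappa$ and $|\nabla_w\kappa|_{s-5/2}\ls|\kappa|_{s-3/2}+X_{s-1}$. So \eqref{geo2} gives $|N\cdot\Delta_Sv_+|_{s-5/2}\ls\Theta$.

Let $\tau$ be the push-forward under $\Psi$ of a smooth compactly supported field tangent to $\Sigma$. Then $\tau\in W_X^{1/2}(\Omega^+)$, and $\tau$ is tangent to $S$. Put $u=\nabla_\tau v_+$. Leibniz' rule gives
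\[
\Delta_S(u\cdot N)-\nabla_\tau(N\cdot\Delta_Sv_+)\in W_X^3,
\]
so $|u\cdot N|_{s-3/2}\ls\Theta$ by \eqref{lap}. Both $\dv u$ and $\curl u-\nabla_\tau\omega_+$ lie in $W_X^{3/2}(\Omega^+)$. Hence \eqref{divcurl} gives $\|u\|_{s-1}\ls\Theta$.

Taking traces, for finitely many $\tau$ that span the tangent spaces, we get $|v_+|_{s-1/2}\ls\Theta$. As $\Delta v_+=\dv\omega_+$, estimate \eqref{dir} yields $\|v_+\|_s\ls\Theta$.

3) \emph{The outer fluid.} Apply \eqref{divcurl} to $v_-$, using $v_-\cdot N=v_+\cdot N$. For $r=s-1$ and $r=s$ we obtain
\[
\|v_-\|_r\ls1+\|\omega_-\|_{r-1}+\|v_+\|_r+|\vp|_{r+1/2}.
\]
Thus $\|v_-\|_{s-1}+\sqrt\rho\,\|v_-\|_s\ls\Theta$. This proves \eqref{equiv}.

\medskip\noindent
\emph{Proof of \eqref{dE}.} The vorticity equation and the Gagliardo--Nirenberg inequalities give, for integers $l$,
\[
\Big|\frac d{dt}\|\omega_\pm\|_l^2\Big|\ls\|\omega_\pm\|_l\|v_\pm\|_{l+1}.
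\]
This bounds the derivative of $E_\omega$.

For $E$ we use that $[\D,\bN]$ and $[\nabla_w,\bN]$ map $H^{r+1}$ to $H^r$ for $-1\le r\le2$. Together with \eqref{geo1}, this gives
\begin{align}
\frac d{dt}(f,g)&=(\D f,g)+(f,\D g)+O(|f|_{1/2}|g|_{1/2}),\label{leib}\\
(\nabla_wf,g)&=-(f,\nabla_wg)+O(|f|_{1/2}|g|_{1/2}).\nonumber
\end{align}
The second identity implies
\begin{equation}\label{AQ}
(\A f,g)=\Q(f,g)+O(\rho|f|_{3/2}|g|_{1/2}).
\end{equation}
Clearly $|\Q(f,g)|\ls|f|_*|g|_*$. By Lemma \ref{press}, $\D a$ and the coefficients of the vector field $[\D,\nabla_w]$ are bounded in $C^1$. Differentiating the three terms of $\Q$ therefore gives
\[
\frac12\frac d{dt}\Q(\xi,\xi)=\Q(\xi,\D\xi)+O(|\xi|_*^2)=\Q(\xi,\zeta)+O(X_s^2).
\]
By \eqref{leib}, \eqref{AQ} and Lemma \ref{system},
\[
\frac12\frac d{dt}(\zeta,\zeta)=-\Q(\xi,\zeta)+O(X_s^2).
\]
The sum of these two identities is \eqref{dE}.\qed

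\subsection{Proof of Theorem \ref{stab}}

\subsubsection{Coercivity}
\begin{lem}\label{coer}
If $\rho\le\Lambda\e$ and \eqref{Kc} holds, then $\Q(f,f)\ge c|f|_*^2-C|f|_0^2$. The constants $c,C>0$ depend only on $\Sigma,K,\Lambda,c_0$.
\end{lem}

\begin{proof}
Let $g=\bN f$. Commuting $\bN$ with $\nabla_w$ and using \eqref{Kc} pointwise, we find
\begin{align*}
\beta'(\nabla_wf,\nabla_wf)&\le\int_S\beta|w|^2|\nabla g|\frac{|\nabla f|}{1+\rho}\,dS+C\rho|f|_1^2\\
&\le(1-c_0)\int_S\Big(\e^2|\nabla g|^2+\frac{a|\nabla f|^2}{(1+\rho)^2}\Big)dS+C\rho|f|_1^2 .
\end{align*}
By Lemma \ref{ops}, the operator $\bN a\bN+(1+\rho)^{-2}\dv_S(a\nabla\,\cdot)$ maps $H^1$ to $L^2$. So we may replace $a|\nabla f|^2/(1+\rho)^2$ by $ag^2$, with error $O(|f|_1|f|_0)$. Thus
\[
\Q(f,f)\ge c_0\int_S(\e^2|\nabla g|^2+ag^2)\,dS-C\rho|f|_1^2-C|f|_1|f|_0 .
\]
The integral controls $\e^2|f|_2^2+|f|_1^2$ up to $C|f|_0^2$. The lemma now follows from Young's inequality and the bounds $\rho|f|_1^2\ls\Lambda\e|f|_2|f|_0$ and $\rho|f|_{3/2}^2\ls\Lambda\e|f|_2|f|_1$.
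\end{proof}

\subsubsection{The energy inequality}\label{ineq}
Choose $K$ larger than twice the bound on $M(0)$ given by $K_0$. Consider a subinterval $[0,t]$ of $[0,1]$ on which the solution is $K$-bounded and \eqref{Kc} holds with $c_0/2$. Since $|\xi|_0\ls X_{s-1/2}$, Lemma \ref{coer}, \eqref{equiv} and \eqref{interp} give
\[
X_s^2\approx C+E+E_\omega
\]
for a large constant $C$. By \eqref{dE} and Gronwall's lemma, $X_s(t)\le C_sX_s(0)$.

Take $s=s_1$. We have $\partial_t\vp=V/(N\cdot\nu)$ and $\|\nabla p_\pm\|_{s_0}\ls\rho_\pm X_{s_1}$. Hence $M$ and $|\vp|_{r_0}$ change by $O(t)$. Along the trajectories of $\bar v$, the quantities $a$ and $w$ also change by $O(t)$, by Lemma \ref{press}. Since $\beta\le\Lambda\e$, the same is true of $\beta|w|^2/(\e\sqrt a)$. So all the assumptions on $[0,t]$ are strictly improved if $t\le T(\Sigma,\Lambda,K_0,c_0)$. A continuity argument gives the stated bounds.

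It remains to see that the solution does not cease to exist earlier. Fix $\rho,\e>0$ and $s=3k$ large. By \cite{SZ3}, data with $\vp\in H^{s+1}$ and $v\in H^s$ launch a unique solution, continuous in these spaces, for a time controlled by their norms. For fixed $\e$, interpolation gives $|f|_*^2\le C\Q(f,f)+C_\e|f|_0^2$ with no sign condition. So Proposition \ref{main} bounds $X_s$, for each $s$, as long as $M$ is bounded and $|\vp|_{r_0}\le\delta$.

At the limiting regularity, \eqref{dE} is justified by mollifying the vorticity and applying $J=(1+\iota L)^{-1}$, $\iota\downarrow0$, to $\xi$ and $\zeta$. This operator commutes with $L$, and $[J,P]=-\iota J[L,P]J$ for $P=\D$, $a\bN$, $\nabla_w\nabla_w$. So the bounds of Lemma \ref{system} persist uniformly in $\iota$. Thus a smooth solution can be continued until $M$ becomes unbounded or $|\vp|_{r_0}$ reaches $\delta$. Since $|\partial_t\vp|_{r_0}\ls1$ while $M\le K$, the second event cannot come first in a short time.\qed

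\subsection{Proof of Theorem \ref{instab}}
We drop the index $m$, and $o(1)$ refers to $m\to\infty$. The unstable wavelength and the growth rate are
\[
h=\frac{\e^2}\rho\to0,\qquad\gamma=\frac{\rho^{3/2}}{\e^2}\to\infty .
\]
They satisfy
\begin{equation}\label{hg}
\frac{\e^2}{h^3}=\frac\rho{h^2}=\gamma^2,\qquad\frac1h=\frac{\e^2}{\rho^2}\gamma^2,\qquad\gamma\le\frac1h .
\end{equation}
Put $y=(\xi,\xi)$ and $z=(\xi,\zeta)$.

\subsubsection{Negative energy forces growth}
\begin{lem}\label{growth}
Fix $K$, $T$, $c>0$ and $s=3k\ge s_1$. There is no sequence of solutions, $K$-bounded on $[0,T]$, whose data satisfy
\begin{equation}\label{init}
E(0)\le-c\gamma^2y(0),\qquad z(0)=o(\gamma y(0)),\qquad E_\omega(0)=O(1),\qquad y(0)\ge\gamma^{s-2}.
\end{equation}
\end{lem}

\begin{proof}
Suppose there is one. Since $\e\ls\rho$, interpolation gives
\[
\rho|f|_{3/2}^2\ls\big(\e^2|f|_2^2\big)^{2/3}\big(\gamma^2|f|_{1/2}^2\big)^{1/3},\qquad|f|_1^2\ls\big(\e^2|f|_2^2\big)^{1/3}\big(\gamma^2|f|_{1/2}^2\big)^{2/3}.
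\]
Hence $|\xi|_*^2\ls\Q(\xi,\xi)+C\gamma^2y$. By \eqref{equiv},
\begin{equation}\label{Xy}
X_s^2\ls1+E+E_\omega+C\gamma^2y .
\end{equation}
Let $[0,t_1]$ be the largest subinterval of $[0,\gamma^{-7/8}]$ on which $y(t')\le2y(t)$ whenever $t'\le t$. On this interval, \eqref{dE}, \eqref{Xy} and Gronwall's lemma give $X_s^2\ls\gamma^2y$. Using \eqref{dE} again, and then \eqref{interp} with $\gamma\sqrt y\gtrsim\gamma^{s/2}$, we get
\begin{equation}\label{Eneg}
E(t)\le-c\gamma^2y(0)+Ct\gamma^2y(t),\qquad X_{s-1/2}\ls(\gamma\sqrt y)^{1-1/(2s)}\ls\gamma^{3/4}\sqrt y .
\end{equation}
Since $\sqrt y\ls X_{s-1/2}$, we also obtain the polynomial bound
\begin{equation}\label{poly}
y\ls\gamma^{4s}.
\end{equation}

By Lemma \ref{system}, \eqref{leib} and \eqref{AQ},
\begin{align*}
y'&=2z+O(\sqrt y\,X_{s-1/2})=2z+O(\gamma^{3/4}y),\\
z'&=(\zeta,\zeta)-\Q(\xi,\xi)+O(X_sX_{s-1/2})=2(\zeta,\zeta)-2E+O(\gamma^{7/4}y).
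\end{align*}
Let $g=z/(\gamma y)$ and $\sigma=\gamma t\le\gamma^{1/8}$. The Cauchy--Schwarz inequality $z^2\le y\,(\zeta,\zeta)$ shows that $g=O(1)$. Together with \eqref{Eneg}, it also gives
\[
\frac{d\log y}{d\sigma}=2g+O(\gamma^{-1/4}),\qquad\frac{dg}{d\sigma}\ge-\frac{2E}{\gamma^2y}-C\gamma^{-1/4}\ge2c\,\frac{y(0)}y-C\gamma^{-1/4}.
\]
The first relation implies $y(0)/y\ge e^{-C\sigma}$. Now integrate the second, using $g(0)=o(1)$ and $\sigma\gamma^{-1/4}\le\gamma^{-1/8}$. Uniformly on $[0,t_1]$, we find
\[
\frac{d\log y}{d\sigma}\ge c'(1-e^{-C\sigma})-o(1),\qquad c'>0 .
\]
Thus $y(t')\le(1+o(1))y(t)$ for $t'\le t\le t_1$. For large $m$ this forces $t_1=\gamma^{-7/8}$. But then $y(t_1)\ge y(0)\exp(c''\gamma^{1/8})$ with $c''>0$, which contradicts \eqref{poly}.
\end{proof}

\subsubsection{Data of negative energy}
The functions $a$ and $w$ of the datum $(S_\vp,v^\vp)$ depend continuously on $\vp\in H^{s_0}$, with values in $C^2(\Sigma)$. Choose $\mathcal U$ so that each $\vp\in\mathcal U$ satisfies $|\vp|_{r_0}<\delta/2$, and \eqref{viol} at some point. Let $\mathcal B_j$ be the set of $\vp\in\mathcal U$ whose solutions are $j$-bounded on $[0,1/j]$ for all $m\ge j$. It suffices to show that each $\mathcal B_j$ is nowhere dense.

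Suppose that $\mathcal B_j$ is dense in an open set containing $\vp_*$. This set contains all smooth functions in some $H^l$ ball about $\vp_*$. Choose $k$ odd, with $s=3k$ satisfying $s/2>\max(l,s_0)+1$.

Let $x_0\in S_*=S_{\vp_*}$ be a point where \eqref{viol} holds. Take a smooth real function $\Phi$ on $S_*$ with $\nabla\Phi=\frac12|w|w$ at $x_0$, and set
\[
P=|\nabla\Phi|^3+\lambda^{-2}a|\nabla\Phi|-(\nabla_w\Phi)^2 .
\]
Then $P(x_0)=\frac18|w|^2(4\lambda^{-2}a-|w|^4)<0$. Take a smooth $\psi\not\equiv0$ supported in a small chart around $x_0$, in which $P\le-c<0$ and $\nabla\Phi\neq0$. By density, for large $m$ we can choose $\vp=\vp_m\in\mathcal B_j$ with
\[
\big|\vp-\vp_*-h^{s/2}\psi\cos(\Phi/h)\big|_{2s}\le h^{2s}.
\]
Then $\vp\to\vp_*$ in $H^{s_0}$, and $\Gamma_r\ls1+h^{s/2-r}$ for $r\le2s$. We verify \eqref{init} for these data, working in the scale $\Gamma$.

By Lemma \ref{ops}, $L^2-(1+\rho)^{-2}(-\Delta_S)^3$ has order $5$. Since $k-1$ is even,
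\[
\xi-(1+\rho)^{1-k}(-\Delta_S)^{(s-3)/2}\kappa\in W_\Gamma^{s-2}.
\]
Insert \eqref{kap}. Every term with fewer than $s-1$ derivatives on a single factor $\vp$ lies in $W^{s-2}_\Gamma$. Therefore
\[
\xi=h^{1-s/2}\big(b\cos(\Phi/h)+e\big),\qquad|e|_r=o(h^{-r})\quad(0\le r\le2),
\]
where $b=(N\cdot\nu)\,\psi\,|\nabla\Phi|^{s-1}$ is computed on $S_*$. By \eqref{osc}, $\bN$ acts on this function, to leading order, as multiplication by $|\nabla\Phi|/h$. Using \eqref{hg} and averaging the oscillations, we find
\begin{align*}
y(0)&=h^{1-s}\Big(\frac12\int_{S_*}b^2|\nabla\Phi|\,dS+o(1)\Big),\\
\Q(\xi,\xi)&=\gamma^2h^{1-s}\Big(\frac12\int_{S_*}b^2|\nabla\Phi|\,P\,dS+o(1)\Big).
\end{align*}
Thus $\Q(\xi,\xi)\le-c\gamma^2y(0)$ for some $c>0$, and $y(0)\ge\gamma^{s-2}$ for large $m$.

Since $U_+$ is a fixed smooth field, $v_+|_S\in W_\Gamma^0$, and \eqref{geo2} gives $\D_+\kappa\in W^2_\Gamma$. Estimate \eqref{divcurl} for $\nabla\theta$ gives $w\in W^1_\Gamma$. Hence $\D\kappa\in W^2_\Gamma+\rho W_\Gamma^3$, and
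\[
|\zeta|_{1/2}\ls h^{(1-s)/2}(1+\rho/h)\ls(1+\sqrt\rho\,\gamma)\sqrt{y(0)}=o\big(\gamma\sqrt{y(0)}\big).
\]
This yields the first two conditions in \eqref{init}. The third holds because $\omega_\pm=\curl U_\pm$. We have contradicted Lemma \ref{growth}.\qed

\subsection{Proof of Corollaries \ref{iff} and \ref{conv}}
\emph{Corollary \ref{iff}.} If (ii) holds, then for large $m$ the hypotheses of Theorem \ref{stab} hold uniformly near the datum. This gives (i).

If (ii) fails, there is a point $x_0$ where $\lambda|w|^2\ge2\sqrt a$, or else $\lambda=\infty$ and we take any $x_0$. Let $d$ be the signed distance to $\Sigma$, $e$ a tangent vector at $x_0$, and $\psi$ a cutoff near $x_0$. The field
\[
u^i=\partial_j\big(\psi\,d\,(e^i\partial_jd-e^j\partial_id)\big)
\]
is divergence free, tangent to $\Sigma$, and equal to $e$ at $x_0$. Adding it to $v^0_-$ does not change $a$. For suitable arbitrarily small $e$, the new datum satisfies \eqref{viol}. Theorem \ref{instab} then contradicts (i).

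\medskip\noindent
\emph{Corollary \ref{conv}.} Let $T^*$ be the supremum of the times $t'\le T$ such that the conclusion holds on $[0,t']$, and take $\Sigma=S^\infty_{T^*}$. Let $t'<T^*$ be close to $T^*$, or $t'=0$ if $T^*=0$. For large $m$, the hypotheses of Theorem \ref{stab} hold at time $t'$, with constants independent of $t'$. We obtain uniform bounds in every Sobolev norm on $[t',t'+T_1]$, with $T_1$ independent of $t'$.

By Lemma \ref{press}, $\nabla p_\pm/\rho_\pm$ and the time derivatives of the unknowns are bounded too, and $p_+|_S=O(\rho+\e^2)$. So a subsequence converges in $C_tH^r_{\rm loc}$, for every $r$. Its limit solves \eqref{E0} with $a>0$, together with the exterior Euler equations.

Smooth solutions of \eqref{E0} with $a>0$ are unique \cite{IPTT}. The exterior flow is unique as well, since the difference $u$ of two such flows is tangent to the boundary and satisfies $\frac d{dt}\|u\|_0^2\ls\|u\|_0^2$. Hence the whole sequence converges to the given solution.

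Finally, $\frac d{dt}\|v_-\|_0^2=2\int_S(q/\rho)V\,dS$. The right side passes to the limit after integration in time, and the limit flow obeys the corresponding identity. So the $L^2$ norms of $v_-$ converge. The convergence is therefore global in $L^2$, and by interpolation in every $H^r$. This extends the conclusion to $[0,\min(T,t'+T_1)]$, and so to $[0,T]$.\qed

\subsection{Proof of Theorem \ref{weak}}
Extend $v^\infty$ to a smooth, compactly supported, divergence-free field $U$ on $[0,T]\times\R^n$. To do so, transfer $v^\infty$ to a fixed domain by the Piola transform and use a linear extension operator \cite{KMPT}. Extend $p^\infty$ to a smooth function $P$ that is negative outside $\overline{\Omega_t^\infty}$ and equals $-1$ outside a compact set. The hypotheses $a>0$ and $p^\infty>0$ give
\[
|P|\approx\min\{1,\dist(x,S_t^\infty)\},\qquad(\chi^\infty-\chi)P=|\chi^\infty-\chi||P| .
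\]
Let $A=\partial_tU+U\cdot\nabla U$. The field $A+\nabla P$ vanishes in $\Omega_t^\infty$, and $\partial_tP+U\cdot\nabla P$ vanishes on $S_t^\infty$. Both are bounded and Lipschitz, so
\begin{equation}\label{AP}
|A+\nabla P|^2\le C(1-\chi^\infty)|P|,\qquad|\partial_tP+U\cdot\nabla P|\le C|P| .
\end{equation}
Define
\[
\mathcal E(t)=\frac12\int\varrho|v-U|^2+d(t)+\int(\chi^\infty-\chi)P,\qquad\mathcal E_0=\frac\rho2\int_{\Omega_0^-}|v^0_--U(0)|^2+\e^2|S_0| .
\]
Test the momentum equation with $U$, and the transport equation with $|U|^2/2$ and $P$. Use also the energy inequality, and the fact that $U$ transports $\chi^\infty$. With $u=v-U$, the result is
\begin{align*}
\mathcal E(t)\le\mathcal E_0&-\int_0^t\!\!\int\varrho\,u\cdot(u\cdot\nabla U)-\int_0^t\!\!\int\nabla U:d\mathfrak R+\int_0^t\!\!\int(\chi^\infty-\chi)(\partial_tP+U\cdot\nabla P)\\
&-\int_0^t\!\!\int\chi\,u\cdot(A+\nabla P)-\rho\int_0^t\!\!\int(1-\chi)\,u\cdot A .
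\end{align*}
By \eqref{AP} and $\chi(1-\chi^\infty)\le|\chi-\chi^\infty|$, the first four integrals are at most $C\int_0^t\mathcal E$. The last is at most $\int_0^t(\mathcal E+\rho\|A\|_{L^2}^2)$. Gronwall's lemma gives $\mathcal E\le C(\rho+\e^2)$.

For $0<\ell\le1$, splitting at distance $\ell$ from $S_t^\infty$ gives $\|\chi-\chi^\infty\|_{L^1}\le C\ell+C\mathcal E/\ell$. Take $\ell=\min(1,\sqrt\rho+\e)$. The other two bounds follow from $\chi v-\chi^\infty v^\infty=\chi u+(\chi-\chi^\infty)U$ and $\int\chi=|\Omega_0^+|$.\qed

\appendix
\section{Supporting material for the proofs}

Let $\Psi-\mathrm{id}$ be the image of $\vp\nu$ under a fixed extension operator $H^r(\Sigma)\to H^{r+1/2}(\R^n)$, $r>0$, whose values are supported in a fixed ball. For small $\delta$ we have $\|\nabla\Psi-I\|_{L^\infty}\le\frac12$. So $\Psi$ is a diffeomorphism that carries the two sides of $\Sigma$ to $\Omega^\pm$. Throughout the appendix, $M\le K$.

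We first recall some geometric formulae \cite[Section 3]{SZ1}. Let $S_t$ move with a velocity $u$, and put $\D_u=\partial_t+u\cdot\nabla$. For $\tau$ tangent to $S$,
\begin{gather}
\tau\cdot\D_uN=-N\cdot\nabla_\tau u,\qquad\D_u\,dS=\dv_Su\,dS,\label{geo1}\\
\D_u\kappa=\mathcal Ku:=-N\cdot\Delta_Su-2\Pi:\nabla^\top u=-\Delta_S(u\cdot N)-|\Pi|^2u\cdot N+u^\top\cdot\nabla\kappa,\label{geo2}\\
\Delta f=\Delta_Sf+\kappa\,\partial_Nf+\nabla^2f(N,N).\label{geo3}
\end{gather}
In a parametrization $x$ of $S$, the curvature $\kappa=-g^{ij}N\cdot\partial_{ij}x$ is linear in $\partial^2x$, with coefficients smooth in $\partial x$. Differentiating twice along the flow of $u$ gives
\begin{equation}\label{geo4}
\D_u^2\kappa=\mathcal K(\D_uu)+\mathcal K_2(u).
\end{equation}
Here $\mathcal K_2(u)$ is a sum of terms $c(\partial x)\,\partial u\,\partial^2u$ and $c(\partial x)\,\partial^2x\,\partial u\,\partial u$. For $x=\Psi|_\Sigma$, the same expression and elliptic regularity give
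\begin{equation}\label{kap}
\kappa+(N\cdot\nu)g^{ij}\partial_{ij}\vp\in W_\Gamma^1,\qquad|\vp|_{r+2}\ls1+|\kappa|_r .
\end{equation}

The next two lemmas are classical.

\begin{lem}[Bounds at a fixed level]\label{low}
There is an integer $s_0=s_0(n)\ge r_0+10$ with the following property. Let $g$ be a function and $\tau$ a tangent field, both bounded in $H^{s_0-2}$. Then, for $|r|\le r_0+3$ and uniformly in $\rho$:
\begin{itemize}
\item $\N_\pm$, $\N_\pm^2+\Delta_S$ and $[\N_\pm,\nabla_\tau]$ are bounded from $H^{r+1}$ to $H^r$;
\item $\N_+-\N_-$ and $[\N_\pm,g]$ are bounded on $H^r$;
\item $\M^{-1}$ is bounded from $H^r$ to $H^{r+1}$ on functions of mean zero.
\end{itemize}
If $b$ and $\Phi$ are fixed smooth functions on $\Sigma$, with $\Phi$ real and $\nabla\Phi\ne0$ on the support of $b$, then
\begin{equation}\label{osc}
\big|\N_\pm(be^{i\Phi/h})-h^{-1}|\nabla\Phi|\,be^{i\Phi/h}\big|_r\ls h^{-r},\qquad0\le r\le2 .
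\end{equation}
\end{lem}

Indeed, $\N_\pm$ is a pseudodifferential operator of order one with the principal symbol of $(-\Delta_S)^{1/2}$ \cite[Chapter 7]{Taylor}. The finitely many bounds listed involve only finitely many derivatives of $\vp$; compare \cite[Theorem A.8]{SZ1}. The operator $\M$ is elliptic, with principal symbol $(1+\rho)|\eta|$, and satisfies $\M\ge\N_-$.

\begin{lem}[Elliptic estimates]\label{ell}
With $r>0$ in \eqref{trace}, $r\ge1$ in \eqref{dir} and \eqref{divcurl}, and $r\geq0$ otherwise,
\begin{align}
|u|_r&\ls\|u\|_{r+1/2}+|\vp|_r\|u\|_{r_0},\label{trace}\\
\|\nabla u\|_r&\ls\|\Delta u\|_{r-1}+|u|_{r+1/2}+\|\nabla u\|_0+|\vp|_{r+1/2}\|\nabla u\|_{r_0},\label{dir}\\
\|u\|_r&\ls\|\dv u\|_{r-1}+\|\curl u\|_{r-1}+|u\cdot N|_{r-1/2}+\|u\|_0+|\vp|_{r+1/2}\|u\|_{r_0},\label{divcurl}\\
|f|_{r+2}&\ls|\Delta_Sf|_r+|f|_0+|\vp|_{r+2}|f|_{r_0},\label{lap}\\
|f|_{r+1}&\ls|Af|_r+|f|_0+|\vp|_{r+1}|f|_{r_0+1},\qquad A\in\{\N_+,\N_-,\M\}.\label{neu}
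\end{align}
For $r\le r_0+3$ the last term in each line may be omitted.
\end{lem}

After pull-back by $\Psi$, these are the usual estimates on fixed smooth domains, for coefficients that are smooth functions of $\nabla\Psi$. The linear dependence on the high norm of $\vp$ comes from freezing the coefficients on a fine partition of unity and applying Moser's product inequality. Estimate \eqref{neu} concerns the Neumann problem or, for $\M$, a transmission problem that is elliptic uniformly in $\rho\in[0,1]$. Sharper estimates of this kind on bounded domains are in \cite{IPTT}.

\begin{lem}[Orders and commutators]\label{ops}
Fix a scale $Z$, a function $g\in W^1$ and a tangent field $\tau\in W^1$.
\begin{enumerate}
\item[(i)] $\N_\pm$ and $\bN$ have order $1$, and $L$ has order $3$. The operators $\N_\pm\M^{-1}$ and $\M^{-1}\N_\pm$ have order $0$, and $\M^{-1}$ maps $W^2$ to $W^1$.
\item[(ii)] $R_\pm=\N_\pm^2+\Delta_S$ has order $1$. The operators $B=\N_+-\N_-$ and $\bar B=\bN-(1+\rho)^{-1}\N_+$ have order $0$.
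\item[(iii)] For $j\ge2$, $[\N_\pm,g]$ and $[\bN,g]$ map $W^j$ to $W^j$, and $[L,g]$ maps $W^j$ to $W^{j+2}$. The commutator $[\bN,\nabla_\tau]$ has order $1$, while $[L,\nabla_\tau]$ and $[L,\bN]$ have order $3$.
\item[(iv)] In the scale $X$, $[\D,\bN]$ has order $1$ and $[\D,L]$ has order $3$.
\item[(v)] If $f\in W^j$ with $j\ge1$, then $|f|_{r+3l}\ls|L^lf|_r+Z_{r+3l+j-1}$ for $r\ge0$ and integers $l\geq1$.
\end{enumerate}
Each of these operators of order $m\le1$ is also bounded from $H^{r+m}$ to $H^r$ for $-1\le r\le2$.
\end{lem}

\begin{proof}
The last assertion follows from Lemma \ref{low} and the formulae below. Lemma \ref{low} also gives the required bounds at low levels $r$, so in direct estimates we may assume $r\ge r_0$.

(i) Estimates \eqref{dir} and \eqref{trace} give $|\N_\pm f|_r\ls|f|_{r+1}+|\vp|_{r+1}|f|_{r_0+1}$. Combine this with \eqref{neu} for $\M$, and use \eqref{convex}.

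(ii) Let $f\in W^j$ and $u=\Ha_\pm f$. Let $\tilde N\in W^{1/2}(\Omega^\pm)$ be a compactly supported extension of $N$. Put $u_1=\tilde N\cdot\nabla u$ and $u_2=u_1-\Ha_\pm(u_1|_S)$. Then $\partial_Nu_1=\N_\pm^2f+\partial_Nu_2$. Computing $\partial_Nu_1$ from \eqref{geo3} instead, we get
\[
R_\pm f=-\kappa\,\partial_Nu+\partial_N\tilde N\cdot\nabla u-\partial_Nu_2,\qquad\Delta u_2=2\nabla\tilde N:\nabla^2u+\Delta\tilde N\cdot\nabla u .
\]
We have $\|\nabla u\|_r\ls Z_{r+j+1/2}$. Since $j\ge1$, it follows that $\|\Delta u_2\|_{r-1}\ls Z_{r+j+1/2}$. Also $\|\nabla u_2\|_0\le\|\nabla u_1\|_0$. So \eqref{dir} gives $\|\nabla u_2\|_r\ls Z_{r+j+1/2}$. Taking traces yields $|R_\pm f|_r\ls Z_{r+j+1}$.

Next we prove an induction principle. Let $\N',\N''\in\{\N_+,\N_-\}$. Suppose that $C$ is bounded from $H^{r+m}$ to $H^r$ for $0\le r\le r_0+1$. Suppose also that $\N'C+C\N''$ maps $W^j$ to $W^{j+m+1}$ for all $j\ge j_0\ge1$. We claim that $C$ maps $W^j$ to $W^{j+m}$ for all $j\ge j_0$.

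Assume that $|Cf|_r\ls Z_{r+j+m}$ is known at some level $r\ge r_0$, for all such $j$. Since $\N''f\in W^{j+1}$, estimates \eqref{neu} and \eqref{convex} give
\[
|Cf|_{r+1}\ls|(\N'C+C\N'')f|_r+|C\N''f|_r+Z_{r+1}|Cf|_{r_0+1}\ls Z_{r+1+j+m}.
\]
This proves the claim.

The principle applies to $B$, because $\N_+B+B\N_-=R_+-R_-$. It then follows that $\bar B=-\beta\N_+\M^{-1}B$ has order $0$.

(iii) For $C=[\N_\pm,P]$ with $P=g$ or $P=\nabla_\tau$, we have
\[
\N_\pm C+C\N_\pm=[R_\pm,P]-[\Delta_S,P].
\]
By Leibniz' rule, $[\Delta_S,g]$ maps $W^j$ to $W^{j+1}$ for $j\ge2$, and $[\Delta_S,\nabla_\tau]$ has order $2$. The operators $R_\pm P$ and $PR_\pm$ separately obey the same bounds. So the induction principle applies, with $j_0=2$ for $g$ and $j_0=1$ for $\nabla_\tau$. The statements for $\bN$ and $L$ follow because $\bar B$ has order $0$. For $[L,\bN]$ we also use that $[\Delta_S,\N_+]=[R_+,\N_+]$ has order $2$.

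(iv) Write $\D=\partial^\circ+\nabla_{\bar v^\top}$, where $\partial^\circ=\partial_t+V\partial_N$. Both $V$ and $\bar v^\top$ lie in $W^1_X$, and (iii) handles the tangential part. If $u=\Ha_\pm f$, then $\partial_tu=\Ha_\pm(\partial^\circ f-V\partial_Nu)$. With \eqref{geo1} and \eqref{geo3} this gives
\[
[\partial^\circ,\N_\pm]f=\mp\big([\N_\pm,V]\N_\pm f+VR_\pm f+\nabla V\cdot\nabla f\big)-\kappa V\N_\pm f,
\]
which has order $1$. For $\tilde f=\M^{-1}\N_-f$, differentiating $\M\tilde f=\N_-f$ gives
\[
[\D,\bN]f=[\D,\N_+]\tilde f+\N_+\M^{-1}\big([\D,\N_-]f-[\D,\M]\tilde f\big),
\]
which has order $1$ as well. Finally, $[\partial^\circ,\Delta_S]f=-2\dv_S(V\Pi\nabla f)+\nabla(V\kappa)\cdot\nabla f$ has order $2$.

(v) Estimates \eqref{lap}, \eqref{neu} and \eqref{convex}, together with the bound on $\bar B$, give
\[
|f|_{r+2}\ls|\Delta_Sf|_r+Z_{r+j+1},\qquad|f|_{r+1}\ls|\bN f|_r+Z_{r+j}.
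\]
Apply these two inequalities alternately.
\end{proof}

\end{document}
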